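\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\title{\bf Positive solutions of critical problems\\ with potentials of arbitrary size\thanks{{\em MSC2020:} Primary 35B33, 58E05, Secondary 35J92, 35R11, 58J05
\newline\indent\; {\em Key Words and Phrases:} critical exponent, vanishing potentials, positive solutions, $p$-Laplacian, fractional Laplacian, configuration spaces}}
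\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the critical equation $(-\Delta)_p^s\,u+V(x)\,u^{p-1}=u^{p^*-1}$ in $\R^N$, with a decaying potential, has a positive solution if and only if its left-hand side is coercive. It has infinitely many if, in addition, $N>sp^2$ and $V$ is positive somewhere. Neither smallness nor symmetry of $V$ is assumed. The results are unconditional for the $p$-Laplacian and for the fractional Laplacian with $s\ge 1/2$. For the general fractional $p$-Laplacian they assume that all positive solutions of the limit equation have the same energy. The same method solves the existence problem of Bahri and Brezis on every closed Riemannian manifold, and extends the Bahri--Coron theorem to the $p$-Laplacian.
\end{abstract}

\section{Introduction and main results}

Let $1<p<\infty$, $0<s\le1$, $N>sp$, and $p^*=Np/(N-sp)$. Set
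\[
E(u)=\int_{\R^{2N}}\frac{|u(x)-u(y)|^p}{|x-y|^{N+sp}}\,dxdy\quad\text{if } s<1,\qquad E(u)=\int_{\R^N}|\nabla u|^p\,dx\quad\text{if } s=1 .
\]
The operator $(-\Delta)_p^s$ is the derivative of $E/p$ on the space $X=\{u\in L^{p^*}(\R^N):E(u)<\infty\}$. It is the fractional $p$-Laplacian when $s<1$, and $-\Delta_p$ when $s=1$. We study weak solutions of
\begin{equation}\label{eq}
(-\Delta)_p^s\,u+V(x)\,u^{p-1}=u^{p^*-1},\qquad u\in X,\quad u>0 \text{ a.e.}
\end{equation}
We write $|\cdot|_q$ for the $L^q$-norm, $S=\inf E(u)/|u|_{p^*}^p$, and $E_V(u)=E(u)+\int V|u|^p$.

Perera, Squassina and Yang \cite{PSY} considered this equation with lower order terms $\lambda K u^{p-1}+\mu L u^{q-1}$, $p<q<p^*$, added to the right-hand side. They found solutions when $\mu$ is large enough to bring a minimax level below the first level of noncompactness. They also observed that if $V\in L^{N/sp}$ is positive, then $\inf E_V(u)/|u|_{p^*}^p$ equals $S$ and is not attained. Thus solutions of the unperturbed equation \eqref{eq} have to be sought above that level.

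For the Laplacian, Benci and Cerami \cite{BeCe} obtained a solution when $V\ge0$ and $|V|_{N/2}<(2^{2/N}-1)S$. This smallness condition keeps the energy below that of two bubbles. See \cite{Al} and \cite{CF} for versions for the $p$-Laplacian and the fractional Laplacian. For radial potentials and $N\ge5$, Chen, Wei and Yan \cite{CWY} constructed infinitely many positive solutions by placing bubbles on a circle. The symmetry assumption was weakened, but not removed, in \cite{PWY}.

Here we dispense with both smallness and symmetry. Our assumptions are:
\begin{description}
\item[$(H_1)$] $V$ is continuous and $|V(x)|\le C(1+|x|)^{-\tau}$ for some $\tau>sp$;
\item[$(H_2)$] $\dfrac1{sp}<1+\dfrac1\gamma$, where $\gamma=\dfrac{N-sp}{p-1}$;
\item[$(Q)$] every nontrivial nonnegative solution $v\in X$ of $(-\Delta)_p^s\,v=v^{p^*-1}$ has $|v|_{p^*}^{p^*}=S^{N/sp}$.
\end{description}
Condition $(H_2)$ holds if $sp\ge1$ or $N\le sp^2$. Property $(Q)$ is a theorem for $s=1$ and all $1<p<N$ \cite{CGS,DMMS,Sci,Ve}, and for $p=2$ and all $s$ \cite{CLO}. For other pairs $(s,p)$ we do not prove it, and our results are conditional on it.

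Nontrivial critical points of
\[
\Phi(u)=\frac1p\,E_V(u)-\frac1{p^*}\int (u^+)^{p^*},\qquad u\in X,
\]
solve \eqref{eq} when $E_V$ is {\em coercive}, that is, when $E_V(u)\ge\kappa\|u\|_X^p$ for some $\kappa>0$. Indeed, testing with $u^-$ gives $u\ge0$, and the strong maximum principle \cite{DQ,Va} applies. Let
\[
m_0=S^{N/sp},\qquad c=\frac sN\,m_0,\qquad \nu(u)=m_0^{-1}(u^+)^{p^*}dx .
\]
We regard $\nu(u)$ as a measure on the sphere $\Sph^N=\R^N\cup\{\infty\}$. The loss of compactness has the following familiar description.

\begin{proposition}\label{PS}
Assume $(H_1)$ and $(Q)$, and let $E_V$ be coercive. Every Palais--Smale sequence $(u_j)$ of $\Phi$ has a subsequence that converges weakly to a critical point $u$ and satisfies
\[
\nu(u_j)\to\nu(u)+\delta_{z_1}+\dots+\delta_{z_k},\qquad \Phi(u_j)\to\Phi(u)+kc
\]
for some $k\ge0$ and some points $z_i\in\Sph^N$, not necessarily distinct.
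\end{proposition}

Our first result characterizes solvability.

\begin{theorem}\label{T1}
Assume $(H_1)$, $(H_2)$ and $(Q)$. Then \eqref{eq} has a solution if and only if $E_V$ is coercive. In particular, it has a solution whenever $V\ge0$.
\end{theorem}

The value $\tau=sp$ cannot be allowed. For $s=1$ and $p=2$, the Pohozaev identity $\int(2V+x\cdot\nabla V)\,u^2=0$ excludes solutions when $V=(1+|x|^2)^{-1}$.

In high dimensions we obtain much more.

\begin{theorem}\label{T2}
Assume $(H_1)$, $(H_2)$ and $(Q)$, and let $E_V$ be coercive. If $N>sp^2$ and $V(x_0)>0$ for some $x_0$, then \eqref{eq} has infinitely many solutions with distinct energies.
\end{theorem}

The counterpart of \eqref{eq} on a closed connected Riemannian manifold $(M,g)$ of dimension $N\ge3$ is
\begin{equation}\label{eqM}
-\Delta_g u+V u=u^{(N+2)/(N-2)},\qquad u>0 .
\end{equation}
Let $V_g=\frac{N-2}{4(N-1)}R_g$, where $R_g$ is the scalar curvature. Coercivity of $-\Delta_g+V$ is necessary for solvability. It is sufficient if $V=V_g$, by the solution of the Yamabe problem \cite{Au,Sch}, and if $N\ge4$ and $V<V_g$ somewhere \cite{Au}. Bahri and Brezis \cite{BB} proved that it is sufficient for every $V$ when $N\le5$, and in higher dimensions under conditions on the homology of $M$. To our knowledge the general case has remained open.

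\begin{theorem}\label{T3}
Let $V\in C^\infty(M)$ and let $-\Delta_g+V$ be coercive. Then \eqref{eqM} has a solution. If $N\ge5$ and $V>V_g$ somewhere, then it has infinitely many solutions with distinct energies.
\end{theorem}

Finally, we extend the theorem of Bahri and Coron \cite{BC} to all $p$. For $p\ne2$, the earlier existence results known to us require a small hole or symmetry \cite{MP,MSS}. See \cite{Me} for recent work on nonexistence.

\begin{theorem}\label{T4}
Let $1<p<N$ and let $\Omega\subset\R^N$ be a smooth bounded domain with $H_d(\Omega;\Z_2)\ne0$ for some $d\ge1$. Then $-\Delta_pu=u^{p^*-1}$ has a positive solution in $W_0^{1,p}(\Omega)$.
\end{theorem}

The proofs have two main ingredients. The first is to superpose bubbles by the operation $u\oplus v=(u^p+v^p)^{1/p}$. The convexity of $E$ as a function of $u^p$ (see \cite{BBL,BF}) makes $\Phi$ subadditive for $\oplus$, and this replaces the expansions of the semilinear theory. Combined with the inductive scheme of \cite{BC,BB}, it gives Theorem \ref{T4} and the low dimensional cases of Theorems \ref{T1} and \ref{T3}.

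In high dimensions this scheme breaks down, since bubbles spread over an $N$-dimensional set collect too much potential energy before they begin to interact. Bubbles on a curve do not. The second ingredient is that, when $n$ is a power of $2$, the configurations of $n$ points lying on a common fiber of a map into $\R^{N-1}$ still form a topologically nontrivial family. This is a Borsuk--Ulam type fact, known from the cohomology of configuration spaces \cite{Hu} and from Gromov's waist theorem \cite{Gr,KHA}. Related minimax families for volume appear in Guth \cite{Gu}. It yields Palais--Smale sequences at levels slightly, but strictly, above $nc$, and by Proposition \ref{PS} these must carry solutions.

\section{Tools from critical point theory}

We use Alexander--Spanier cohomology with coefficients in $\Z_2$, and write $H_c^*$ for cohomology with compact supports. In this section $X$ is any Banach space, $\Phi\in C^1(X)$, $\Phi^a=\{\Phi<a\}$, and $c>0$, $r>1$ are constants.

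Let $Z$ be a compact smooth manifold, possibly with boundary. Let $\cM$ be the cone of finite nonnegative measures on $Z$, with the norm dual to the Lipschitz norm, which induces weak convergence on $\cM$. The set $Z_k=\{\delta_{z_1}+\dots+\delta_{z_k}\}$ is a symmetric product of $Z$, hence a compact polyhedron. So there is a retraction $\pi_k$ onto $Z_k$ from a neighborhood of $Z_k$ in $\cM$. We assume:
\begin{description}
\item[$(A_1)$] $\Phi(0)=0$, and there is a ball centered at $0$ on which $\Phi\ge0$ and on whose boundary $\inf\Phi>0$;
\item[$(A_2)$] $\nu:X\to\cM$ is continuous, is Lipschitz on every set on which it is bounded, and has atomless values.
\end{description}
Let $Y$ be a closed connected smooth manifold of dimension $d\ge1$ and let $\iota:Y\to Z$ be continuous. Suppose that for all small $\eps>0$ and all measures $\sigma=\sum_{i=1}^kt_i\delta_{y_i}$ with $t_i\ge0$ and $y_i\in Y$ we are given $f_\eps(\sigma)\in X$, with $f_\eps(0)=0$. For each fixed $k\ge1$ we assume:
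\begin{description}
\item[$(A_3)$] $f_\eps(\sigma)$ is continuous in $(\eps,t_1,y_1,\dots,t_k,y_k)$, and $\limsup_{\eps\to0}\sup_\sigma\Phi(f_\eps(\sigma))\le kc$. There is $T>1$, independent of $\eps$, such that $\Phi(f_\eps(\sigma))<0$ if some $t_i\ge T$.
\item[$(A_4)$] Let $\eps\to0$ and $(t_i,y_i)\to(\bar t_i,\bar y_i)$ along a sequence. If the points $\iota(\bar y_i)$ are distinct, then $\nu(f_\eps(\sigma))\to\sum\bar t_i^{\,r}\delta_{\iota(\bar y_i)}$. If $\Phi(f_\eps(\sigma))\ge kc$ along the sequence, then all $\bar t_i=1$ and $\nu(f_\eps(\sigma))\to\sum\delta_{\iota(\bar y_i)}$, whether or not these points are distinct.
\end{description}
We call a family $\cA$ of subsets of $Y$ {\em thin} if there are $\kappa_\eps>0$ and $\theta_\eps$, with $\theta_\eps\to0$ as $\eps\to0$, such that
\begin{equation}\label{thin}
\Phi\Big(f_\eps\Big(\sum_{i=1}^kt_i\delta_{y_i}\Big)\Big)\le kc+\theta_\eps-k\kappa_\eps
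\end{equation}
for all $k$, all $t_i\ge0$, and all $y_1,\dots,y_k$ in a common member of $\cA$. A Palais--Smale sequence $(u_j)$ is {\em atomic} if, for some $k\ge1$, its level is $kc$ and $\dist(\nu(u_j),Z_k)\to0$.

The first theorem is a cohomological form of the argument of Bahri and Coron \cite{BC}.

\begin{theorem}\label{A1}
Assume $(A_1)$--$(A_4)$. If $\{Y\}$ is thin and $\iota_*[Y]\ne0$ in $H_d(Z;\Z_2)$, then $\Phi$ has a Palais--Smale sequence at a positive level that is not atomic.
\end{theorem}

\begin{proof}
Suppose not. Fix $\eps_0$ with $\theta_\eps<c$ for $\eps\le\eps_0$, and then $n$ with $n\kappa_{\eps_0}>\theta_{\eps_0}$. Put $W_k=\Phi^{(k+1)c}$ for $k\ge-1$. Choose $\omega\in H^d(Z)$ with $\iota^*\omega\ne0$. Represent it by a map $\phi$ from $Z$ to a topological abelian group of type $K(\Z_2,d)$. The map $\sum\delta_{z_i}\mapsto\sum\phi(z_i)$ defines a class $\omega_k\in H^d(Z_k)$.

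{\em Step 1: classes on the sublevel sets.} By $(A_2)$ there are no critical points at positive levels. So there is a locally Lipschitz vector field $v$ on $X$ with $\|v\|\le1$, $\Phi'v\le0$, and $\Phi'v\le-\frac12\|\Phi'\|$ where $\Phi\ge c/2$.

Let $1\le k\le n$ and $N_\eta=\{u:\dist(\nu(u),Z_k)<\eta\}$, with $\eta$ so small that $\pi_k$ is defined on the $\eta$-neighborhood of $Z_k$. For small $\beta\in(0,c)$, $\|\Phi'\|$ is bounded away from zero on $\{kc\le\Phi\le kc+\beta\}\setminus N_{\eta/2}$. By $(A_2)$, an orbit of $v$ needs a definite time to pass from $N_{\eta/2}$ to $X\setminus N_\eta$. Hence, after decreasing $\beta$, the forward orbits starting in $N_{\eta/2}\cap\Phi^{kc+\beta}$ stay in $N_\eta\cup W_{k-1}$.

Let $W'$ be the union of these orbits and $W_{k-1}$. It is open and forward invariant. An orbit in $W_k$ that never enters $W_{k-1}$ contains a Palais--Smale sequence, which is atomic. So every orbit in $W_k$ enters $W'$, and compact sets do so in finite time. Thus $W'\subset W_k$ is a homotopy equivalence, and by excision
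\[
H^*(W_k,W_{k-1})\cong H^*(W'\cap N_\eta,\,W_{k-1}\cap N_\eta).
\]
Multiplication by $(\pi_k\circ\nu)^*\omega_k$ on the right defines an operator $\widehat\omega_k$ of degree $d$ on $H^*(W_k,W_{k-1})$.

By $(A_1)$ and the mountain pass theorem, the component of $0$ in $W_0$ does not meet $W_{-1}$. Let $\alpha_0\in H^0(W_0,W_{-1})$ be its characteristic function, and set
\[
\alpha_k=\widehat\omega_k(\delta\alpha_{k-1})\in H^{k(d+1)}(W_k,W_{k-1}),
\]
where $\delta$ is the coboundary of the triple $(W_k,W_{k-1},W_{k-2})$.

{\em Step 2: a model.} Take $T$ from $(A_3)$ with $k=n$. Consider the $n$-th symmetric product of the cone $(Y\times[0,T])/(Y\times\{0\})$. For $-1\le k\le n$, let $B_k$ be the closed subset where either some $t_i=T$, or at most $k$ of the $t_i$ are nonzero. Then $Y_k=B_k\setminus B_{k-1}$ is the $k$-th symmetric product of $Y\times(0,T)$, and $H^*(B_k,B_{k-1})=H_c^*(Y_k)$. Outside a closed subpolyhedron of codimension $d+1\ge2$, $Y_k$ is a connected manifold. So $H_c^{k(d+1)}(Y_k)=\Z_2$. Let $e_k$ be its generator. Define $\iota_k:Y_k\to Z_k$ by $\{(y_i,t_i)\}\mapsto\sum\delta_{\iota(y_i)}$. We claim that
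\begin{equation}\label{model}
\iota_k^*\omega_k\smile\delta e_{k-1}=e_k .
\end{equation}
Let $O\subset Y_{k-1}$ be a product of $k-1$ disjoint open balls in $Y\times(1,T)$. Then $e_{k-1}$ is the extension by zero of the generator $o$ of $H_c^*(O)$. The product of $O$ with the open cone $\{t<1\}$ is open in $Y_{k-1}\cup Y_k$. So $\delta e_{k-1}$ is the extension by zero of $o\times1\times e\in H_c^*(O\times Y\times(0,1))$, where $e$ generates $H_c^1((0,1))$. As $O$ is contractible, $\iota_k^*\omega_k$ restricts to $1\times\iota^*\omega\times1$ on this set. The product $o\times\iota^*\omega\times e$ is the top class, which proves \eqref{model}.

{\em Step 3: comparison.} By \eqref{thin} and $(A_3)$, $f_\eps(B_k)\subset W_k$ for all $k$ and all $\eps\le\eps_0$. So $f_\eps^*\alpha_k\in H_c^*(Y_k)$ does not depend on $\eps$. For $k\geq1$, the set $K=\{\sigma\in B_k:\Phi(f_\eps(\sigma))\ge kc\}$ is a compact subset of $Y_k$. By $(A_3)$ and $(A_4)$, for small $\eps$ it lies in the open set
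\[
G=\big\{\sigma\in Y_k:\Phi(f_\eps(\sigma))<kc+\beta,\ \|\nu(f_\eps(\sigma))-\iota_k(\sigma)\|<\eta/2\big\}.
\]
We have $f_\eps(G)\subset W'\cap N_\eta$. Applying $\pi_k$ to line segments shows that $\pi_k\circ\nu\circ f_\eps$ is homotopic to $\iota_k$ on $G$. Since $f_\eps^*$ factors through $H^*(B_k,B_k\setminus K)\cong H^*(G,G\setminus K)$, we get
\[
f_\eps^*\alpha_k=\iota_k^*\omega_k\smile\delta f_\eps^*\alpha_{k-1}.
\]
As $f_\eps^*\alpha_0=e_0$, \eqref{model} gives $f_\eps^*\alpha_n=e_n\ne0$. But $f_{\eps_0}(B_n)\subset W_{n-1}$ by \eqref{thin} and the choice of $n$, so $f_{\eps_0}^*\alpha_n=0$.
\end{proof}

For the second theorem, let $Y=Z$ have dimension $N$ and let $\iota$ be the identity. Let $\cE_n\subset\cM$ be the set of measures $\sum_{i=1}^nt_i\delta_{y_i}$ with $t_i>0$ and distinct $y_i$. It is a manifold of dimension $n(N+1)$. The elements of $\cE_n\cap Z_n$ are called {\em configurations}. For a continuous map $F:Y\to\R^{N-1}$, let
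\[
\cL_n=\{\sigma\in\cE_n: F\text{ is constant on the support of }\sigma\}.
\]
The construction in the next lemma is classical (see \cite{Hu,Gr,KHA}).

\begin{lemma}\label{BU}
Let $B\subset Y$ be open and nonempty, and let $n=2^\ell$. There is a closed submanifold $P\subset\cE_n$, consisting of configurations in $B$, whose Poincar\'e dual $\alpha_P\in H_c^*(\cE_n)$ has nonzero restriction to $H_c^*(\cL_n)$.
\end{lemma}

\begin{proof}
We may identify $B$ with $\R^N$. Let $P_0$ consist of the configuration $\{0\}$, and let $P_{\ell+1}$ consist of the configurations
\[
\big(v+\tfrac1{10}A\big)\cup\big(-v+\tfrac1{10}A'\big),\qquad v\in\Sph^{N-1},\quad A,A'\in P_\ell .
\]
Each configuration in $P_\ell$ has barycenter $0$ and lies in the ball of radius $10/9$. So the two clusters, and their barycenters $\pm v$, can be recovered from the union. It follows that $P=P_\ell$ is a compact submanifold without boundary, covered by $(\Sph^{N-1})^{n-1}$. Moreover, the $n$ points modulo translations and the $n-1$ unit vectors $v_j$ used to build them are related by an invertible linear substitution with scalar coefficients.

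Let $\xi$ be the vector bundle over $\cE_n$ whose fiber at $\sigma$ is the space of maps from the support of $\sigma$ to $\R^{N-1}$, modulo constants.  Its rank is $(n-1)(N-1)=\dim P$. Let $w$ be its top Stiefel--Whitney class. The coordinate projection $\R^N\to\R^{N-1}$ gives a section of $\xi$ over $P$, which vanishes exactly when every $v_j$ is vertical. This describes a single configuration, and the zero is nondegenerate by the last statement of the previous paragraph. Hence $\langle w,[P]\rangle=1$, that is, $w\smile\alpha_P\ne0$.

The map $F$ gives a section of $\xi$ without zeros on $\cE_n\setminus\cL_n$, so $w$ vanishes there. Therefore $\alpha_P$ is not in the image of $H_c^*(\cE_n\setminus\cL_n)$. By exactness its restriction to $\cL_n$ is nonzero.
\end{proof}

Let $P$ be a compact set of configurations and $\cN_\eta=\{\mu\in\cM:\dist(\mu,P)\le\eta\}$. We say that $P$ {\em has a barrier} if there are $\eta,\beta>0$ with $\cN_\eta\cap Z_n\subset\cE_n$, and a continuous map $\Pi:\cN_\eta\to\cE_n$ equal to the identity on $\cN_\eta\cap\cE_n$, such that on the set
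\[
\cD=\{u\in X:\nu(u)\in\cN_\eta,\ \Pi(\nu(u))\in P\}
\]
we have
\begin{equation}\label{barrier}
\Phi(u)\ge nc,\qquad\text{and}\quad\Phi(u)\ge nc+\beta\ \text{ if }\dist(\nu(u),P)=\eta .
\end{equation}

\begin{theorem}\label{A2}
Assume $(A_2)$--$(A_4)$ with $Y=Z$. Suppose that the fibers of a continuous map $F:Y\to\R^{N-1}$ form a thin family, and that, for some nonempty open set $B$ and all $n$, every compact set of $n$-point configurations in $B$ has a barrier. Then, for each $\theta\in(0,c)$ and all large $n=2^\ell$, $\Phi$ has a Palais--Smale sequence at a level in $(nc,nc+\theta)$.
\end{theorem}

\begin{proof}
Fix $\eps_0$ with $\theta_\eps<\theta$ for $\eps\le\eps_0$, and let $n=2^\ell$ satisfy $n\kappa_{\eps_0}>\theta_{\eps_0}$. Take $P$ from Lemma \ref{BU}, and a barrier for $P$ with $\beta<\theta$.

Put $W=\Phi^{nc+\beta}$. By \eqref{barrier}, the relatively closed set $\cD\cap W$ lies in the open set $O=\{u\in W:\dist(\nu(u),P)<\eta\}$. Pulling back the Thom class in $H^*(\cE_n,\cE_n\setminus P)$ by $\Pi\circ\nu$, we obtain a class in $H^*(O,O\setminus\cD)\cong H^*(W,W\setminus\cD)$. As $\cD$ does not meet $\Phi^{nc}$, it restricts to a class $\alpha\in H^*(W,\Phi^{nc})$.

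For small $\eps$, $(A_3)$ shows that $f_\eps(\cE_n)\subset W$, and that $\{\sigma\in\cE_n:\Phi(f_\eps(\sigma))\ge nc\}$ is compact. For the latter, note that if a weight tends to zero or two points collide, then the limit has at most $n-1$ atoms. So $f_\eps^*\alpha\in H_c^*(\cE_n)$ is defined. We claim that
\begin{equation}\label{pull}
f_\eps^*\alpha=\alpha_P\quad\text{for small }\eps .
\end{equation}
Let $G$ be a small closed tubular neighborhood of $P$ in $\cE_n$. Suppose that $f_\eps(\sigma)\in\cD$ along a sequence with $\eps\to0$. By $(A_4)$, along a subsequence $\sigma$ and $\nu(f_\eps(\sigma))$ have a common limit $\mu\in Z_n\cap\cN_\eta$, and $\mu=\Pi(\mu)\in P$. Hence $f_\eps^{-1}(\cD)$ lies in the interior of $G$ for small $\eps$. On $G$, the maps $\Pi\circ\nu\circ f_\eps$ converge uniformly to $\sum t_i\delta_{y_i}\mapsto\sum t_i^r\delta_{y_i}$. Deforming $r$ to $1$, we see that for small $\eps$ they are homotopic to the inclusion as maps $(G,\partial G)\to(\cE_n,\cE_n\setminus P)$. This proves \eqref{pull}. Fix $\eps_1\le\eps_0$ for which it holds.

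Suppose there is no Palais--Smale sequence at any level in $(nc,nc+\theta)$. By the deformation lemma, $W\subset\Phi^{nc+\theta}$ is a homotopy equivalence, so $\alpha$ extends to a class $\widetilde\alpha\in H^*(\Phi^{nc+\theta},\Phi^{nc})$. By \eqref{thin}, $f_\eps(\cL_n)\subset\Phi^{nc+\theta}$ for $\eps_1\le\eps\le\eps_0$. By $(A_3)$, and by \eqref{thin} with $k=n-1$, the set of $(\eps,\sigma)\in[\eps_1,\eps_0]\times\cL_n$ with $\Phi(f_\eps(\sigma))\ge nc$ is compact. So $f_\eps^*\widetilde\alpha\in H_c^*(\cL_n)$ does not depend on $\eps\in[\eps_1,\eps_0]$. It is nonzero at $\eps_1$ by \eqref{pull} and Lemma \ref{BU}. It is zero at $\eps_0$, because $f_{\eps_0}(\cL_n)\subset\Phi^{nc}$ by \eqref{thin}. This is a contradiction.
\end{proof}

\section{Preliminaries}

We return to the notation of the introduction, put $r=p^*/p$, and assume that $E_V$ is coercive. Then $(A_1)$ and $(A_2)$ hold with $Z=\Sph^N$. By a {\em rescaling} we mean a map $u\mapsto\lambda^{-(N-sp)/p}u((\cdot-x)/\lambda)$.

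\begin{proof}[Proof of Proposition \ref{PS}]
The argument is the usual one (cf.\ \cite{MW}). We first recall why a bounded sequence $(w_j)\subset X$ with $\inf|w_j|_{p^*}>0$ has a rescaled subsequence with nonzero weak limit. Let $T_lw=\min\{(|w|-2^l)^+,2^l\}$ for $l\in\Z$. Then $\sum_lE(T_lw)\le E(w)$, and so
\[
|w|_{p^*}^{p^*}\le C\sum_l|T_lw|_{p^*}^{p^*}\le C\,E(w)\,\sup_l|T_lw|_{p^*}^{p^*-p}.
\]
After a dilation, $|T_0w_j|_{p^*}$ is therefore bounded below, while $T_0w_j$ is bounded in $W^{s,p}(\R^N)$. Summing the Sobolev inequality over unit cubes, we find cubes on which the $L^{p^*}$-norm of $T_0w_j$ is bounded below. Since $T_0w_j\le\min\{1,|w_j|\}$, the assertion follows from local compactness in $L^1$.

Now let $(u_j)$ be a Palais--Smale sequence. Testing with $u_j$ and $u_j^-$ shows that it is bounded, that $u_j^-\to0$, and that $\Phi(u_j)=c\,\nu(u_j)(\Sph^N)+o(1)$. So it is enough to prove the statement about measures. A subsequence converges weakly and a.e.\ to a critical point $u$. When $s=1$ we use here the a.e.\ convergence of the gradients \cite{BM}.

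Let $(g_j)$ be a divergent sequence of rescalings. Since $V\in L^{N/sp}$, we have $\int|V||g_j\varphi|^p\to0$ for every $\varphi\in X$. Hence every weak limit of $g_j^{-1}u_j$ is a nonnegative solution of the equation in $(Q)$.

Start from $w_j^0=u_j-u$. If $w_j^k\not\to0$ in $L^{p^*}$, choose rescalings with $(g_j^{k+1})^{-1}w_j^k\rightharpoonup v^{k+1}\ne0$ along a subsequence, and set $w_j^{k+1}=w_j^k-g_j^{k+1}v^{k+1}$. Inductively, $w_j^k\rightharpoonup0$ and $(g_j^i)^{-1}w_j^k\rightharpoonup0$ for $i\le k$. So $g_j^{k+1}$ and $(g_j^i)^{-1}g_j^{k+1}$ diverge, and $v^{k+1}$ is also the weak limit of $(g_j^{k+1})^{-1}u_j$. By $(Q)$, $\nu(v^{k+1})$ has mass one. By the Brezis--Lieb lemma,
\[
|w_j^k|^{p^*}-|w_j^{k+1}|^{p^*}-|g_j^{k+1}v^{k+1}|^{p^*}\to0\quad\text{in }L^1,
\]
and likewise $|u_j|^{p^*}-|w_j^0|^{p^*}-|u|^{p^*}\to0$. So the process stops after finitely many steps. Along a subsequence, each $\nu(g_j^iv^i)$ tends to a Dirac mass on $\Sph^N$.
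\end{proof}

\subsection{Superposition of bubbles}

For $u,v\ge0$ let $G(u,v)=\Phi(u)+\Phi(v)-\Phi(u\oplus v)$. The potential cancels, and
\begin{equation}\label{G}
G(u,v)=\frac1p\big(E(u)+E(v)-E(u\oplus v)\big)+\frac1{p^*}\int\big((u\oplus v)^{p^*}-u^{p^*}-v^{p^*}\big).
\end{equation}
Both terms are integrals of nonnegative functions. For the first term this is the triangle inequality in $\ell^p$ if $s<1$, and H\"older's inequality if $s=1$. If $u,v>0$, its integrand vanishes only where $(u/v)(x)=(u/v)(y)$, respectively where $\nabla(u/v)=0$.

By \cite{BMS}, $S$ has a bounded, positive, radially decreasing minimizer $U$, and $|x|^\gamma U(x)$ has a positive limit at infinity. For $s=1$, $U$ is a multiple of $(1+|x|^{p/(p-1)})^{-(N-p)/p}$. We normalize $U$ so that $E(U)=|U|_{p^*}^{p^*}=m_0$, and write $U_{x,\lambda}$ for its rescalings. Note that $p\gamma=N-sp+\gamma$.

\begin{lemma}\label{gain}
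There is $\kappa>0$ such that $G(t^{1/p}U_{x,\lambda},\,t'^{1/p}U_{x',\lambda'})\ge\kappa\,(1+|x-x'|/\lambda)^{-\gamma}$ whenever $t,\,t',\,\lambda'/\lambda\in[1/2,2]$.
\end{lemma}

\begin{proof}
We may take $x=0$ and $\lambda=1$, and argue along a sequence of parameters. If $\ell=|x'|$ stays bounded, then the second term in \eqref{G} is bounded below. If $\ell\to\infty$, replace each of the two functions $u$ by $\ell^\gamma u(\ell\,\cdot)$. This multiplies the first term by $\ell^\gamma$. Along a subsequence the new functions converge a.e., together with their gradients if $s=1$, to positive multiples of $|z|^{-\gamma}$ and $|z-e|^{-\gamma}$ with $|e|=1$. These are not proportional, and Fatou's lemma concludes the proof.
\end{proof}

The next lemma uses only \eqref{G}, so it also applies on domains and manifolds.

\begin{lemma}\label{family}
Let $\varphi_{\eps,y}\in X$ be nonnegative and continuous in $\eps>0$ and $y\in Y$, and let $0<b'<b$. Suppose that, uniformly as $\eps\to0$:
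\begin{enumerate}
\item[(i)] $E_V(\varphi_{\eps,y})\le m_0+C\eps^b$, \ $|\varphi_{\eps,y}|_{p^*}^{p^*}=m_0+O(\eps^b)$, \ and \ $\nu(\varphi_{\eps,y})\to\delta_{\iota(y)}$;
\item[(ii)] each $A\in\cA$ is a union of at most $m_\eps=o(\eps^{-b})$ sets, called cells, such that
\[
G(t^{1/p}\varphi_{\eps,y},\,t'^{1/p}\varphi_{\eps,y'})\ge\kappa\,\eps^{b'}
\]
if $y,y'$ lie in the same cell and $t,t'\in[1/2,2]$.
\end{enumerate}
Then $f_\eps(\sum t_i\delta_{y_i})=(\sum t_i\,\varphi_{\eps,y_i}^p)^{1/p}$ satisfies $(A_3)$ and $(A_4)$, and $\cA$ is thin.
\end{lemma}

\begin{proof}
Continuity of $f_\eps$ follows from dominated convergence. With $u_i=t_i^{1/p}\varphi_{\eps,y_i}$, \eqref{G} gives
\begin{equation}\label{sub}
\Phi(f_\eps(\sigma))\le\sum_i\Phi(u_i)-\frac1{p^*}\,\Big|f_\eps(\sigma)^{p^*}-\sum_iu_i^{p^*}\Big|_1 .
\end{equation}
By (i), $\Phi(u_i)\le m_0\,(t_i/p-t_i^r/p^*)+C\eps^b(t_i+t_i^r)$. The first term on the right has the strict maximum $c$ at $t_i=1$. So there are $C_1,\delta_0>0$ such that, for small $\eps$,
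\[
\Phi(u_i)\le c+C_1\eps^b,\qquad\Phi(u_i)\le c-\delta_0\ \text{ if }t_i\notin[1/2,2],
\]
and $\Phi(u_i)\to-\infty$ uniformly as $t_i\to\infty$. This gives $(A_3)$.

In $(A_4)$, the $L^1$-norm in \eqref{sub} tends to zero if the concentration points are distinct. If instead $\Phi(f_\eps(\sigma))\ge kc$, then \eqref{sub} forces this norm to tend to zero and each $t_i$ to tend to one. In both cases the conclusion follows from (i).

To prove \eqref{thin}, let all $y_i$ lie in $A\in\cA$. Pair off the indices with $t_i\in[1/2,2]$ within each cell, leaving at most $m_\eps$ of them single. For each pair and small $\eps$,
\[
\Phi(u_i\oplus u_j)\le2c+2C_1\eps^b-\kappa\eps^{b'}\le2(c-\eps^b).
\]
Subadditivity now gives $\Phi(f_\eps(\sigma))\le kc+(C_1+1)\,m_\eps\eps^b-k\eps^b$.
\end{proof}

For $d$-dimensional sets we will use cells of size $\eps^{1-a}$, with the following choice of exponents. If $0<b_0\le\gamma$ and $1/b_0<1/d+1/\gamma$, then there are $a$ and $b$ with
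\begin{equation}\label{exp}
0<a<1,\qquad a\gamma<b<b_0,\qquad d\,(1-a)<b .
\end{equation}
Indeed, take $b$ close to $b_0$ and $a$ close to $b/\gamma$.

\begin{proposition}\label{upper}
Assume $(H_1)$ and let $Y=Z=\Sph^N$.
\begin{enumerate}
\item[(a)] If $N\le sp^2$, there are maps $f_\eps$ satisfying $(A_3)$ and $(A_4)$ for which $\{Y\}$ is thin.
\item[(b)] If $(H_2)$ holds, there are such maps for which the fibers of the linear projection $F:\Sph^N\to\R^{N-1}$ form a thin family.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $b_0=\min\{\gamma,sp\}$. Take $d=N$ in case (a), where $b_0=\gamma$, and $d=1$ in case (b). Choose $a,b$ as in \eqref{exp}. We may assume $\tau<N$. Define $L$ by $(\eps L)^{sp-\tau}=\eps^b$, so that $\eps L\to\infty$. For $y\in\R^N\cup\{\infty\}$ let $\varphi_{\eps,y}=U_{x,\lambda}$, where
\[
(x,\lambda)=\begin{cases}\big(y,\ \eps\max\{1,|y|\}\big),&|y|\le L,\\[2pt]
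\big(L^2y/|y|^2,\ \eps L\big),&|y|\ge L.\end{cases}
\]
This is continuous in $(\eps,y)$, and $\nu(\varphi_{\eps,y})\to\delta_y$ uniformly on $\Sph^N$. Since $b<\gamma$, we have $U(z)^p\le C|z|^{-(N-sp+b)}$. As also $0<b<sp$, for $|y|\le L$ we get
\[
\int|V|\,U_{x,\lambda}^p\le C\lambda^b\int\frac{dz}{(1+|z|)^{sp}\,|z-x|^{N-sp+b}}\le\frac{C\lambda^b}{(1+|x|)^b}\le C\eps^b .
\]
For $|y|\ge L$, rearrangement gives $\int|V|\,U_{x,\lambda}^p\le C\lambda^{sp-\tau}\int|z|^{-\tau}U^p\le C\eps^b$. So (i) of Lemma \ref{family} holds.

Split $\Sph^N$ into $\{|y|\le1\}$, $\{|y|\ge L\}$ and $O(|\log\eps|)$ dyadic shells. On each piece the centers $x$ lie in a ball of some radius $R$, and $\lambda\in[\eps R/2,\eps R]$. Divide this ball into cubes of side $\eps^{1-a}R$, and use them as cells. By Lemma \ref{gain}, $G\ge\kappa\eps^{a\gamma}$ within a cell. Each piece has $O(\eps^{-N(1-a)})$ cells.

The fibers of $F$ are circles or points. Stereographic projection and inversion take circles to circles or lines, so a fiber meets only $O(\eps^{-(1-a)})$ cells of each piece. In both cases $m_\eps=O(\eps^{-d(1-a)}|\log\eps|)=o(\eps^{-b})$, and Lemma \ref{family} applies.
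\end{proof}

\subsection{The barrier}

We show next that, for $N>sp^2$, a positive potential outweighs the interaction of concentrated bubbles. Fix a smooth radial function $\zeta$ with $0\le\zeta\le1$, $\zeta=1$ on $B_1(0)$, and support in $B_2(0)$. Given $\rho>0$ and points $x_1,\dots,x_n$ at mutual distances at least $5\rho$, put
\[
\zeta_i=\zeta\Big(\frac{\cdot-x_i}\rho\Big),\qquad\zeta_0=1-\sum_{i=1}^n\zeta_i,\qquad\chi_i=\zeta_i\,\Big(\sum_{j=0}^n\zeta_j^p\Big)^{-1/p}.
\]
Then $\chi_i\in C^1$ and $\sum_{i=0}^n\chi_i^p=1$. The constants below may depend on $n$ and $\rho$, but not on the points.

\begin{lemma}\label{IMS}
For each $\alpha>0$ there is $\delta>0$ such that, if $0\le w\in X$ and $|\{w>0\}|\le\delta$, then
\[
\sum_{i=0}^nE(\chi_iw)\le E(w)+\alpha\,E(\chi_0w)+\alpha\,|w|_p^p .
\]
\end{lemma}

\begin{proof}
We use $|A+B|^p\le|A|^p+C(|A|^{p-1}|B|+|B|^p)$. We also use the following consequence of the H\"older and Sobolev inequalities:
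\begin{equation}\label{FK}
|\chi_0w|_p^p\le C\delta^{sp/N}E(\chi_0w).
\end{equation}

Let $s=1$ and $J=\sum_i|\nabla\chi_i|^p$. We have
\[
\sum_{i\ge1}\chi_i^{p-1}|\nabla\chi_i|=\chi_0^{p-1}|\nabla\chi_0|,\qquad\chi_0|\nabla w|\le|\nabla(\chi_0w)|+w|\nabla\chi_0| .
\]
So Young's inequality gives
\[
\sum_i|\nabla(\chi_iw)|^p\le|\nabla w|^p+\frac\alpha2\,|\nabla(\chi_0w)|^p+C_\alpha Jw^p .
\]
The function $J$ is continuous, has compact support, and vanishes where $\chi_0$ does. Hence $C_\alpha J\le\alpha+C_\alpha'\chi_0^p$, and we conclude by \eqref{FK}.

Let $s<1$. Write $Dv=v(x)-v(y)$ and $e=\sum_i|D(\chi_iw)|^p-|Dw|^p$. Note that $e=0$ unless $w(x)w(y)>0$. If $|x-y|\ge\rho$, then $e\le C(w(x)^p+w(y)^p)$. If $|x-y|<\rho$, write $D(\chi_iw)=\chi_i(x)Dw+w(y)D\chi_i$ and $\bar\chi=\max\{\chi_0(x),\chi_0(y)\}$. At most one $\chi_i$ with $i\ge1$ is nonzero at $x$ or $y$, so
\[
\chi_i(x)^{p-1}|D\chi_i|\le|D(\chi_i^p)|\le|D(\chi_0^p)|\le C\bar\chi^{\,p-1}|x-y| .
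\]
Also $\bar\chi\,|Dw|\le|D(\chi_0w)|+C(w(x)+w(y))|x-y|$. By Young's inequality, in all cases
\[
e\le\alpha\,|D(\chi_0w)|^p+C_\alpha\big(w(x)^p+w(y)^p\big)\min\{|x-y|,\rho\}^p .
\]
Integrate over $\{w>0\}^2$ against $|x-y|^{-N-sp}$. The function $\min\{|z|,\rho\}^p|z|^{-N-sp}$ is integrable, so its integral over sets of measure $\delta$ tends to zero with $\delta$.
\end{proof}

\begin{proposition}\label{lower}
Assume $(H_1)$ and $N>sp^2$, and let $V\ge v_0>0$ on an open ball $B$. Then every compact set $P$ of $n$-point configurations in $B$ has a barrier.
\end{proposition}

\begin{proof}
Choose $\rho$ so that the points of each configuration in $P$ are at distance at least $6\rho$ from each other and from $\partial B$. For small $\eta$ and $\mu\in\cN_\eta$, write $\pi_n(\mu)=\sum\delta_{x_i}$, form the functions $\chi_i$, and set
\[
m_i=\int\chi_i^{p^*}d\mu,\qquad\xi_i=\frac1{m_i}\int x\,\chi_i^{p^*}d\mu,\qquad\Pi(\mu)=\sum_{i=1}^nm_i\,\delta_{\xi_i}.
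\]
As $\eta\to0$, $\|\mu-\pi_n(\mu)\|\to0$ uniformly on $\cN_\eta$. So, for small $\eta$, $\Pi$ is well defined and continuous, and it is the identity on $\cN_\eta\cap\cE_n$.

Let $u\in\cD$. By coercivity $\Phi(u)\ge\Phi(u^+)$, so we may assume $u\ge0$. By the definition of $\cD$,
\begin{equation}\label{mass}
|\chi_iu|_{p^*}^{p^*}=m_0,\qquad i=1,\dots,n .
\end{equation}
We shall fix small numbers $\alpha$, $\delta$ and $\eta$, in this order. Let $h\ge0$ be the least number with $|\{u>h\}|\le\delta$, and put
\[
z=\min\{u,h\},\qquad w=u-z,\qquad w_i=\chi_iw,\qquad\cR=|z|_{p^*}^p+|w_0|_{p^*}^p+|w|_p^p .
\]
If $h>0$, then $|\{u\ge h\}|\ge\delta$. So in all cases $h\le\delta^{-1/p^*}|z|_{p^*}$.

{\em Step 1: the energy.} Since $z$ and $w$ are nondecreasing functions of $u$, we have $E(u)\ge E(z)+E(w)$. On $B$ we have $Vu^p\ge Vz^p+v_0w^p$. Outside $B$ we have $w=w_0$ and $Vu^p\ge Vz^p-\alpha|V|z^p-C_\alpha w_0^p$. With Lemma \ref{IMS}, this gives
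\[
E_V(u)\ge\sum_{i\ge1}E(w_i)+E_V(z)-\alpha\int|V|z^p+(1-\alpha)E(w_0)+(v_0-\alpha)|w|_p^p-C_\alpha|w_0|_p^p .
\]
Using coercivity for $z$ and \eqref{FK} for $w_0$, we can fix $\alpha$ and then $\delta$ so that, for some $\kappa>0$,
\begin{equation}\label{en}
E_V(u)\ge\sum_{i\ge1}E(w_i)+\kappa\cR .
\end{equation}

{\em Step 2: the critical term.} Let $\Lambda=\int(u^{p^*}-\sum_{i\ge1}w_i^{p^*})$. Since $1-\sum_{i\ge1}\chi_i^{p^*}\le r\chi_0^p$,
\begin{equation}\label{Lam}
0\le\Lambda\le C|z|_{p^*}^{p^*}+C|w_0|_{p^*}^p\Big(\int_{\{\chi_0>0\}}u^{p^*}\Big)^{1-p/p^*}+Ch\int w^{p^*-1}.
\end{equation}
As $\eta\to0$, the integral of $u^{p^*}$ outside balls of any fixed radius around the $x_i$ tends to zero, uniformly on $\cD$. Since $\delta$ is fixed, it follows that $h\to0$ and $\cR\to0$. So the first two terms in \eqref{Lam} are $o(\cR)$.

For the third term we have $\int w^{p^*-1}\le C|w|_p^\vartheta$ with some $\vartheta>p-1$. Indeed, if $p^*-1\le p$, then H\"older's inequality on $\{w>0\}$ gives $\vartheta=p^*-1$. Otherwise, interpolation between $L^p$ and $L^{p^*}$ gives $\vartheta=p/(p^*-p)=(N-sp)/sp$, which exceeds $p-1$ because $N>sp^2$. Hence the third term is at most $C\cR^{(1+\vartheta)/p}$, and $\Lambda=o(\cR)$.

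{\em Step 3: conclusion.} By \eqref{mass}, $m_0-\Lambda\le|w_i|_{p^*}^{p^*}\le m_0$ for $i\ge1$. Consequently $S|w_i|_{p^*}^p\ge m_0-\Lambda$ and $|u|_{p^*}^{p^*}\le nm_0+\Lambda$. By \eqref{en} and Step 2, we can fix $\eta$ so that
\begin{equation}\label{final}
\Phi(u)\ge nc+\frac\kappa{2p}\,\cR+\frac1p\sum_{i\ge1}\big(E(w_i)-S|w_i|_{p^*}^p\big)\qquad\text{for all }u\in\cD .
\end{equation}
In particular, $\Phi\ge nc$ on $\cD$.

Suppose the second part of \eqref{barrier} fails for every $\beta$. Then there is a sequence in $\cD$ with $\dist(\nu(u),P)=\eta$ and $\Phi(u)\to nc$. By \eqref{final} and \eqref{Lam}, $\cR\to0$ and $\Lambda\to0$. For $i\geq1$, $w_i$ is then a minimizing sequence for $S$, supported in $B$, that tends to zero in $L^p$. By the concentration-compactness lemma \cite{Li,MS}, along a subsequence $w_i^{p^*}dx\to\sum_la_l\delta_{z_l}$ with $\lim E(w_i)\ge S\sum_la_l^{p/p^*}$. Strict concavity leaves a single atom, of mass $m_0$. Thus $\nu(u)$ converges to some $\mu\in Z_n\cap\cN_\eta$, and $\mu=\Pi(\mu)\in P$. This contradicts $\dist(\mu,P)=\eta$.
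\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{T2}]
By Propositions \ref{upper}(b) and \ref{lower}, Theorem \ref{A2} applies. So for each $\theta\in(0,c)$ there is a Palais--Smale sequence at a level in $(nc,nc+\theta)$ for some $n$. By Proposition \ref{PS} there is a critical point $u$ such that $\Phi(u)$ is congruent modulo $c$ to a number in $(0,\theta)$. In particular $u\ne0$, so $u$ solves \eqref{eq}. As $\theta$ is arbitrarily small, infinitely many distinct energies occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $E_V$ be coercive, and suppose that there is no solution. By Proposition \ref{PS}, all Palais--Smale sequences at positive levels are atomic. If $N\le sp^2$, this contradicts Theorem \ref{A1} and Proposition \ref{upper}(a). If $N>sp^2$, then $V\le0$ by Theorem \ref{T2}. Also $V\not\equiv0$, for otherwise $U$ is a solution. Hence $\max_{t\ge0}\Phi(tU)<c$, and the mountain pass theorem gives a Palais--Smale sequence at a level in $(0,c)$. This is again a contradiction.

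Conversely, let $u$ solve \eqref{eq} and let $\varphi\in C_c^\infty(\R^N)$. Test the equation with $|\varphi|^p/(u+\delta)^{p-1}$, apply Picone's inequality (see \cite{BF}), and let $\delta\to0$. This gives
\[
E_V(\varphi)\ge\int u^{p^*-p}\,|\varphi|^p,
\]
which extends to $X$ by density. If $E_V$ were not coercive, there would be $\varphi_j\rightharpoonup\varphi$ with $E(\varphi_j)=1$ and $E_V(\varphi_j)\to0$. The potential term is weakly continuous because $V\in L^{N/sp}$. So $\int V|\varphi|^p=-1$ and $E_V(\varphi)\le0$, contrary to the last inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Here $s=1$, $p=2$, $\gamma=N-2$, $X=H^1(M)$ and $Y=Z=M$. We define $E$, $\Phi$ and $\nu$ using the Riemannian volume. Conditions $(A_1)$ and $(A_2)$ hold. Proposition \ref{PS}, with points $z_i\in M$, follows from Struwe's decomposition on manifolds \cite[Chapter 3]{DHR}.

{\em The test functions.} Fix $\rho_0$ less than the injectivity radius. Write $U_\eps(t)$ for the value of $U_{0,\eps}$ at distance $t$ from the origin, and set
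\begin{equation}\label{cut}
\varphi_{\eps,y}=\big(U_\eps(\dist(\cdot,y))-U_\eps(\rho_0)\big)^+ .
\end{equation}
In normal coordinates the volume element is $1+O(|x|^2)$. For every $b<b_0=\min\{2,N-2\}$,
\[
\int_{|x|<\rho_0}\Big(U_{0,\eps}^2+|x|^2|\nabla U_{0,\eps}|^2+|x|^2U_{0,\eps}^{2^*}\Big)\,dx=O(\eps^b).
\]
In the Euclidean integrals, the truncation in \eqref{cut} does not increase $E$, and it lowers the critical integral by at most
\begin{equation}\label{trunc}
p^*\,U_\eps(\rho_0)\int_{\R^N}U_{0,\eps}^{p^*-1}=O(\eps^\gamma).
\end{equation}
This gives (i) of Lemma \ref{family}.

If $\ell=\dist(y,y')\le\eps^{1-a}$ with $0<a<1$, then $G\ge\kappa\eps^{a\gamma}$ for weights in $[1/2,2]$ and small $\eps$. Indeed, after dilating normal coordinates by $1/\max\{\ell,\eps\}$, the metric becomes Euclidean in the limit and the constant subtracted in \eqref{cut} disappears. So the proof of Lemma \ref{gain} applies. We may therefore use sets of diameter $\eps^{1-a}$ as cells.

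{\em The case $N\le4$.} Here $b_0=\gamma$, so \eqref{exp} can be satisfied with $d=N$. By Lemma \ref{family}, $\{M\}$ is thin. Theorem \ref{A1} gives a Palais--Smale sequence at a positive level that is not atomic, and hence a solution.

{\em The case $N\ge5$.} If $V\le V_g$ everywhere, then a solution exists by the results of \cite{Au,Sch} recalled in the introduction. So let $V(x_0)>V_g(x_0)$.

Choose a smooth $\psi>0$ with $\psi(x_0)=1$ and $V_g(x_0)<\Delta_g\psi(x_0)<V(x_0)$. Under $\tilde g=\psi^{4/(N-2)}g$ and $u=\psi\tilde u$, equation \eqref{eqM} keeps its form and its energies. The functions $V$ and $V_g$ are replaced by $\psi^{1-2^*}(-\Delta_g\psi+V\psi)$ and $\psi^{1-2^*}(-\Delta_g\psi+V_g\psi)$. We may therefore assume that $R_g(x_0)<0<V(x_0)$.

By a theorem of Druet \cite{Dr}, the Euclidean isoperimetric inequality holds for all smooth subsets of a sufficiently small ball around a point of negative scalar curvature. By symmetrization, there is a coordinate ball $B\ni x_0$ such that $V\ge v_0>0$ on $B$ and $E(w)\ge S|w|_{2^*}^2$ for all $w\in H_0^1(B)$.

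The proofs of Lemma \ref{IMS} and Proposition \ref{lower} now apply, with cut-off functions and barycenters taken in the coordinates of $B$. They use the sharp Sobolev inequality only for $w_1,\dots,w_n$, which are supported in $B$. For $w_0$ they use $|w_0|_{2^*}^2\le CE(w_0)$, which holds on $M$ for functions whose support has small volume. Thus compact sets of configurations in $B$ have barriers.

Finally, take a smooth triangulation of $M$. Let $F:M\to\R^{N-1}$ be affine on each simplex and send the vertices to points in general position. Each fiber meets each $N$-simplex in at most a segment, so it is covered by $O(\eps^{-(1-a)})$ cells. Since $b_0=2$, \eqref{exp} can be satisfied with $d=1$, and the fibers form a thin family by Lemma \ref{family}. Theorem \ref{A2} applies, and we conclude as in the proof of Theorem \ref{T2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $s=1$, $V=0$, $X=W_0^{1,p}(\Omega)$ and $Z=\overline\Omega$. By Thom's theorem \cite{Th}, there are a closed connected $d$-manifold $Y$ and a smooth map $\iota:Y\to\Omega$ with $\iota_*[Y]\ne0$ in $H_d(\Omega;\Z_2)\cong H_d(Z;\Z_2)$.

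Define $\varphi_{\eps,y}$ by \eqref{cut}, with center $\iota(y)$ and $\rho_0<\dist(\iota(Y),\partial\Omega)$. Estimate \eqref{trunc} is valid for all $p$, since $\gamma(p^*-1)>N$. So (i) of Lemma \ref{family} holds for every $b<\gamma$. Choose $a,b$ as in \eqref{exp} with $b_0=\gamma$, and cover $Y$ by $O(\eps^{-d(1-a)})$ cells whose images have diameter at most $\eps^{1-a}$. As in the preceding proof, $G\ge\kappa\eps^{a\gamma}$ within a cell. Hence $\{Y\}$ is thin, and Theorem \ref{A1} gives a Palais--Smale sequence $(u_j)$ at a positive level that is not atomic.

We have $u_j^-\to0$. By the global compactness theorem of Mercuri and Willem \cite{MW}, such a sequence is, up to a subsequence and an error tending to zero, the sum of a nonnegative solution in $\Omega$ and finitely many concentrating nonnegative solutions in $\R^N$, and the energies add. By $(Q)$, which holds since $s=1$, each of the latter has energy $c$ and contributes a unit Dirac mass to the limit of $\nu(u_j)$. If zero were the only nonnegative solution in $\Omega$, then $(u_j)$ would be atomic. So there is a nontrivial one, and it is positive by \cite{Va}.
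\end{proof}

\end{document}
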